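\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}

\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diag}{diag}
\newcommand{\sL}{\mathscr L}
\newcommand{\sE}{\mathscr E}
\newcommand{\bA}{\mathbb A}
\newcommand{\bI}{\mathbb I}
\newcommand{\bJ}{\mathbb J}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
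\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fT}{\mathfrak T}
\newcommand{\vep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\oB}{\overline B}
\newcommand{\oP}{\overline P}

\begin{document}
\title{On $\sL$-invariants of cusp forms over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\PGL_n$ over a global field of characteristic $p$ which is Steinberg at a place $x$. We prove that the automorphic $\sL$-invariants of $\pi$, which are given by $p$-adic integrals over the flag variety, coincide with the $\sL$-invariants at $x$ of the overconvergent $F$-isocrystal of $\pi$. This extends the Gekeler--Reversat description of Tate periods to every rank, with no hypothesis at the other places. As a consequence, the $\sL$-invariants at the single place $x$ determine $\pi$ up to twist.
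\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a global field of characteristic $p$ with adele ring $\bA$. Let $x$ be a place of $F$, let $K=F_x$, and let $v_K$ be the normalized valuation of $K$. Put $G=\PGL_n$ with $n\ge 2$. Let $\pi$ be a cuspidal automorphic representation of $G(\bA)$ whose component $\pi_x$ is the Steinberg representation. We take coefficients in a sufficiently large finite extension $E$ of $\bQ_p$.

For $n=2$, Drinfeld \cite{Dr} attached to $\pi$ an abelian variety with split toric reduction at $x$, and Gekeler and Reversat \cite{GkR} computed its Tate periods from the cusp form. For $n>2$ there is no such abelian variety. The $\ell$-adic representations of $\pi$ are no substitute, because the principal units of $K$ are $\ell$-divisible. However, both sides of the formula of Gekeler and Reversat have counterparts in every rank, and the problem is to compare them.

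On the automorphic side, $\pi$ defines $p$-adic measures on the flag variety of $G(K)$ which are invariant under $x$-arithmetic groups. The construction of Darmon, Spie{\ss} and Gehrmann \cite{Da,Sp1,Ge} then yields an \emph{automorphic $\sL$-invariant} $\sL_i(\pi,\psi)\in E$ for each $i\in\{1,\dots,n-1\}$ and each continuous homomorphism $\psi:K^*\to E$.

On the arithmetic side, Abe \cite{A1} attached to $\pi$ an overconvergent $F$-isocrystal $M_\pi$ of rank $n$. Over $K$ it is a successive extension of the Tate objects of slopes $0,1,\dots,n-1$. The extension between the slopes $i-1$ and $i$ is classified by a \emph{period} $q_i\in\widehat{K^*}\otimes_{\bZ_p}E$, where the hat denotes $p$-adic completion. We prove (Theorem \ref{theo:main}) that $v_K(q_i)\neq0$ and
\begin{equation}\label{eq:main}
\sL_i(\pi,\psi)\,=\,\frac{\psi(q_i)}{v_K(q_i)}
\end{equation}
for all $i$ and $\psi$. There is no condition on $p$, on $n$, or on the other components of $\pi$. This settles, for $\PGL_n$, the function field form of the conjectured equality of automorphic and Fontaine--Mazur $\sL$-invariants. Earlier work is discussed in Remark \ref{rem:history}.

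It follows that the automorphic $\sL$-invariants determine the whole isocrystal $M_\pi$ over $K$, that they determine $\pi$ up to twist, and that the periods they define are transcendental (Corollary \ref{cor:main}).

The proof has three parts. In Section \ref{sec:hida} we construct Hida families through $\pi$. The adelic quotient is not compact and its stabilizers have order divisible by $p$, so the usual finiteness arguments are not available. We use instead a finiteness property over the Hecke algebra at an auxiliary place. As in the work of Gehrmann and Rosso \cite{GeR}, the tangent vectors of these families span the kernel of $\sL_i(\pi,\cdot)$. It remains to see that they annihilate $q_i$.

In Section \ref{sec:five} we prove this when $\pi$ is Steinberg at four further places. Then $M_\pi$ occurs in the crystalline cohomology of the projective moduli varieties of $\mathcal D$-elliptic sheaves \cite{LRS}. Cohomology with coefficients in a character with values in the dual numbers gives a first order deformation of $M_\pi$, to which we apply the obstruction argument of Greenberg and Stevens \cite{GS}. This way of producing a deformation is due to Spie{\ss} \cite{Sp2}, who used it for the \'etale cohomology of Shimura curves.

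In Section \ref{sec:bc} we show that the tangent vectors do not change under a base change in which $x$ splits completely. Such a base change supplies the missing Steinberg places.

\section{Ordinary $F$-isocrystals and extensions of the Steinberg representation}
\label{sec:local}

\paragraph{Notation} In this section $K$ is a local field of characteristic $p$ with valuation ring $\cO_K$ and uniformizer $\varpi$. The reciprocity map sends $\varpi$ to a geometric Frobenius. We write $\cO$ for the valuation ring of $E$ and $E[\vep]$ for the dual numbers. Homomorphisms of topological groups are always continuous. Every $\psi\in\Hom(K^*,E)$ extends to a linear form on $\widehat{K^*}\otimes_{\bZ_p}E$, and these forms separate points.

Let $T\subset G(K)$ be the diagonal torus and $T_0$ its maximal compact subgroup. Let $\oB$ be the lower triangular Borel subgroup and $N_0$ the group of upper unipotent matrices over $\cO_K$. For $t$ in $T^+=\{t\in T\mid tN_0t^{-1}\subseteq N_0\}$ we have the operator $U_t=\sum_{\nu\in N_0/tN_0t^{-1}}\nu t$ on $N_0$-invariant vectors. Let $\alpha_1,\dots,\alpha_{n-1}$ be the simple roots, and let $\oP_i\supset\oB$ be the parabolic subgroup whose Levi factor has the roots $\pm\alpha_i$.

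If $\eta$ is a homomorphism defined on $T$, then $\eta_j$ denotes its restriction to the $j$-th diagonal entry. For $\eta\in\Hom(T,E)$ we put
\[
\eta^{(i)}=\eta\circ\alpha_i^\vee=\eta_i-\eta_{i+1}\in\Hom(K^*,E).
\]
The map $\eta\mapsto\eta^{(i)}$ is surjective.

\paragraph{Ordinary $F$-isocrystals} Let $A$ be a finite field, a global or local field of characteristic $p$, or the valuation ring of such a local field. It has a finite $p$-basis, hence a flat $p$-adically complete lift $\cC(A)$ with a lift $\sigma$ of the absolute Frobenius. An $F$-isocrystal over $A$ is a finite projective $\cC(A)[1/p]$-module with a connection $\nabla$ and a horizontal $\sigma$-linear map $\varphi$ whose linearization is bijective. The unit object is $\one$, and $M(-j)$ is $M$ with $\varphi$ multiplied by $p^j$. For objects with an action of $E$ we count ranks relative to $E$.

We use two standard facts (see \cite{Ka,K3}). An $F$-isocrystal with constant Newton polygon has a functorial slope filtration. The unit-root objects are the objects $D(V)$ attached to $p$-adic representations $V$ of the fundamental group of $A$; over a field with $p^d$ elements, $\varphi^d$ corresponds to the geometric Frobenius.

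If $A$ is a field with separable closure $A_s$ and $V_0\subset V$ is a stable lattice, then functorially in $V$ and $A$
\begin{equation}\label{eq:kummer}
\Ext^1(\one(-1),D(V))\,=\,\Big(\varprojlim_r H^1_{\rm fppf}(A,V_0\otimes\mu_{p^r})\Big)\otimes\bQ\,=\,\big(V\otimes_{\bZ_p}\widehat{A_s^*}\big)^{\Gal(A_s/A)}.
\end{equation}
Indeed, such an extension contains a Dieudonn\'e lattice. By Dieudonn\'e theory \cite{dJ} and Cartier duality it corresponds, up to isogeny, to an extension of $\bQ_p/\bZ_p$ by $V_0\otimes\mu_{p^\infty}$. The second equality is Kummer theory together with $\mu_{p^r}(A_s)=1$.

An $F$-isocrystal $M$ of rank $n$ with $E$-action is called \emph{ordinary} if the graded pieces of its slope filtration are $D(\chi_j)(1-j)$, $j=1,\dots,n$, for characters $\chi_j$ with values in $E^*$. Suppose that $A$ is a field. Take the subquotient of slopes $i-1$ and $i$, twist it by $D(\chi_{i+1}^{-1})(i-1)$, and pull back along $\bQ_p\subset E$. By \eqref{eq:kummer} this gives a class
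\[
q_i(M)\in\big(E(\chi_i\chi_{i+1}^{-1})\otimes_{\bZ_p}\widehat{A_s^*}\big)^{\Gal(A_s/A)},
\]
well defined up to $E^*$. We say that $M$ is \emph{of Tate type} if $A=K$ and all $\chi_j$ are trivial. In this case $q_i(M)\in\widehat{K^*}\otimes_{\bZ_p}E$.

The following lemma is the argument of (\cite{GS}, \S3) in characteristic $p$.

\begin{lemma}\label{lem:GS}
Let $M$ be of Tate type. Let $\widetilde M$ be an $F$-isocrystal over $K$ with an action of $E[\vep]$, flat over $E[\vep]$, such that $\widetilde M/\vep\widetilde M\cong M$. Write the characters of its graded pieces as $1+\vep\eta_j$ with $\eta_j\in\Hom(K^*,E)$. Then $(\eta_i-\eta_{i+1})(q_i(M))=0$.
\end{lemma}

\begin{proof}
Put $\psi=\eta_i-\eta_{i+1}$, and let $V$ be $E[\vep]$ with Galois action $1+\vep\psi$. The construction of $q_i$, applied to $\widetilde M$, gives a class in the group \eqref{eq:kummer} for $V$ which lifts $q_i(M)$. So $q_i(M)$ is killed by the connecting homomorphism in flat cohomology attached to $0\to E\to V\to E\to0$. This homomorphism is the cup product with $\psi$. Under $H^2(K,\mu_{p^r})=\mathrm{Br}(K)[p^r]=\bZ/p^r$ it becomes $a\mapsto\pm\psi(a)$ by local class field theory (\cite{Se}, Ch.~XIV, \S1).
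\end{proof}

\begin{lemma}\label{lem:determined}
An $F$-isocrystal $M$ of Tate type is determined up to isomorphism by the subspaces $Eq_i(M)$, $1\le i\le n-1$.
\end{lemma}

\begin{proof}
By induction on $n$ it suffices to show that $\Ext^1(\one(-j),\one)=0$ for $j\ge2$. An extension has a basis $e_1,e_2$, where $e_1$ spans the unit object and
\[
\nabla e_2=e_1\otimes\omega,\qquad \varphi e_2=p^je_2+ae_1,\qquad \sigma(\omega)=p^j\omega+da.
\]
Write the elements of $\cC(K)[1/p]$ as Laurent series in a variable $\tau$ with $\sigma(\tau)=\tau^p$. Put $\theta(\sum a_k\tau^k)=\sum\sigma^{-1}(a_{pk})\tau^k$ and $\theta(b\,d\tau/\tau)=\theta(b)\,d\tau/\tau$. Then $\theta\sigma(\omega)=p\omega$ and $\theta(da)=p\,d\theta(a)$. Hence $\omega=p^{j-1}\theta(\omega)+d\theta(a)$, and iteration gives $\omega=d\big(\sum_{k\ge0}p^{jk}\theta^{k+1}(a)\big)$. After changing $e_2$ we may thus assume that $\omega=0$, so that $a$ is constant. Since $p^j-\sigma$ is bijective on constants, the extension splits.
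\end{proof}

\paragraph{Extensions of the Steinberg representation} For a parabolic subgroup $Q$ let $C_Q$ be the space of continuous functions $Q\backslash G(K)\to E$, and let $C^\infty_Q$ be the subspace of locally constant functions. The Steinberg representation is $\St=C^\infty_{\oB}/\sum_iC^\infty_{\oP_i}$. Let $u_0$ be the characteristic function of $\oB N_0$. It satisfies $U_tu_0=u_0$, and its image spans the Iwahori invariants of $\St$. Its translates generate the group of locally constant $\bZ$-valued functions on $\oB\backslash G(K)$.

For $\eta\in\Hom(T,E)$ let $I(\eta)$ be the continuous induction of the character $1+\vep\eta$ from $\oB$ to $G(K)$. Let $\sE_i(\eta)\subset I(\eta)$ consist of the functions whose reduction modulo $\vep$ lies in $C^\infty_{\oP_i}$. There is an exact sequence
\begin{equation}\label{eq:ext}
0\longrightarrow C_{\oB}\stackrel{\vep}{\longrightarrow}\sE_i(\eta)\longrightarrow C^\infty_{\oP_i}\longrightarrow0.
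\end{equation}

\begin{lemma}\label{lem:nonsplit}
Suppose that $\eta(T_0)=0$ and $\eta^{(i)}\neq0$. Then every $G(K)$-equivariant map from the smooth vectors of $\sE_i(\eta)$ to $\St$ vanishes on $\vep C^\infty_{\oB}$.
\end{lemma}

\begin{proof}
Let $L$ be the Levi factor of $\oP_i$. The representation of smooth vectors is $\Ind_{\oP_i}^{G(K)}\sE_L$, where $\sE_L$ is the analogous smooth representation of $L$. It is an extension of the trivial representation by $C^\infty(\mathbb P^1(K),E)$. By Bernstein's second adjointness, a map as in the lemma corresponds to an $L$-equivariant map $\sE_L\to\St_L$.

Suppose that the latter is non-zero on $C^\infty(\mathbb P^1(K),E)$. Then its kernel has dimension two and contains a function $u\equiv1\bmod\vep$. The group $\SL_2(K)$ acts trivially on this finite-dimensional smooth representation. This contradicts $u(\alpha_i^\vee(\varpi))=(1+\vep\eta^{(i)}(\varpi))u(1)$.
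\end{proof}

We shall also use the adjunction between parabolic induction and ordinary parts. It is due to Emerton \cite{Em}, and to Vign\'eras \cite{Vi} for local fields of any characteristic. Let $A$ be a local $\cO$-algebra of finite cardinality, $\delta:T\to A^*$ a smooth character and $V$ an admissible smooth $A[G(K)]$-module. Let $u_\delta\in\Ind_{\oB}^{G(K)}\delta$ be the function with support $\oB N_0$ which equals $1$ on $N_0$. Then evaluation at $u_\delta$ is a bijection
\begin{equation}\label{eq:adj}
\Hom_{A[G(K)]}\big(\Ind_{\oB}^{G(K)}\delta,V\big)\,\cong\,\{v\in V^{N_0}\mid U_tv=\delta(t)v\text{ for all }t\in T^+\}.
\end{equation}

\section{Automorphic and crystalline $\sL$-invariants}
\label{sec:linv}

From now on $F$, $x$, $K$ and $\pi$ are as in the introduction, and $X$ is the smooth projective curve of $F$. We fix an isomorphism $\overline\bQ_p\cong\mathbb C$ and enlarge $E$ when necessary. For a place $y$ let $\cO_y$, $k_y$ and $Q_y$ be the valuation ring of $F_y$, its residue field and the cardinality of $k_y$. Let $T_{y,i}$ be the spherical Hecke operator of $\diag(\varpi_y,\dots,\varpi_y,1,\dots,1)$, with $i$ entries equal to a uniformizer $\varpi_y$. The Hecke polynomial is
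\[
P_y(Z)=\sum_{i=0}^n(-1)^iQ_y^{i(i-1)/2}\,T_{y,i}\,Z^{n-i}.
\]

\paragraph{Automorphic $\sL$-invariants} For $v\neq x$ let $\cK_v\subseteq G(\cO_v)$ be the image of the group of matrices whose last row is congruent to $(0,\dots,0,*)$ modulo the conductor of $\pi_v$. Then $\pi_v^{\cK_v}$ is a line \cite{JPSS}. Put $\cK^x=\prod_{v\ne x}\cK_v$, so that $\pi^{\cK^x}\cong\St$.

Let $f\in\pi^{\cK^x}$ be a non-zero $E$-valued Iwahori-fixed form. Let $\Psi:C^\infty_{\oB}\to\St\cong\pi^{\cK^x}$ be the equivariant map with $\Psi(u_0)=f$. Cusp forms have compact support, so $f$ is bounded. Hence $\Psi$ extends continuously to a map from $C_{\oB}$ to the bounded functions on $G(F)\backslash G(\bA)/\cK^x$.

Let $h$ run through representatives of the finite set $G(F)\backslash G(\bA^x)/\cK^x$, and put $\Gamma_h=G(F)\cap h\cK^xh^{-1}$. Then $\mu_h(u)=\Psi(u)(1,h)$ is a $\Gamma_h$-invariant measure on $\oB\backslash G(K)$ which vanishes on every $C_{\oP_i}$. The obstruction to extending the $\mu_h$ to invariant linear forms on $\sE_i(\eta)$ in \eqref{eq:ext} is a class
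\[
c_i(\eta)\in\bigoplus_hH^1\big(\Gamma_h,\Hom_E(C^\infty_{\oP_i},E)\big).
\]
To make it explicit, choose a continuous function $\ell:G(K)\to E$ with $\ell(bg)=\eta(b)+\ell(g)$ for $b\in\oB$. Then $c_i(\eta)$ is represented by the cocycles
\[
\gamma\longmapsto\Big(u\mapsto\int_{\oB\backslash G(K)}u\cdot(\gamma\ell-\ell)\,d\mu_h\Big).
\]
In particular $c_i$ is linear. If $\eta^{(i)}=0$, then $\eta$ extends to $\oP_i$ and we can choose $\ell$ so that $\gamma\ell-\ell\in C_{\oP_i}$, which gives $c_i(\eta)=0$. So $c_i(\eta)$ depends only on $\psi=\eta^{(i)}$, and we denote it by $c_i(\psi)$.

\begin{prop}\label{prop:line}
(a) We have $c_i(v_K)\neq0$.

(b) For every $\psi\in\Hom(K^*,E)$ the class $c_i(\psi)$ is a multiple of $c_i(v_K)$.
\end{prop}

\begin{proof}
(a) Choose $\eta$ trivial on $T_0$ with $\eta^{(i)}=v_K$. If $c_i(\eta)=0$, then $\Psi$ extends to an equivariant map from the smooth vectors of $\sE_i(\eta)$ to the smooth functions on $G(F)\backslash G(\bA)/\cK^x$. Integration against the compactly supported forms in $\pi^\vee$ is an equivariant projection from this space of functions onto $\pi^{\cK^x}\cong\St$. The composite contradicts Lemma \ref{lem:nonsplit}.

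Part (b) will be proved at the end of Section \ref{sec:hida}.
\end{proof}

\begin{df}
The automorphic $\sL$-invariant $\sL_i(\pi,\psi)\in E$ is defined by $c_i(\psi)=\sL_i(\pi,\psi)\,c_i(v_K)$.
\end{df}

This is the definition of \cite{Ge} in cohomological degree $0$, except that we use $C^\infty_{\oP_i}$ in place of its generalized Steinberg quotient.

\paragraph{Crystalline $\sL$-invariants} Let $\Pi$ be a cuspidal representation of $G(\bA)$. By \cite{A1} there is an absolutely irreducible overconvergent $F$-isocrystal $M_\Pi$ of rank $n$ on the unramified locus of $\Pi$ whose Frobenius at $y$ has characteristic polynomial $P_y(\Pi,Z)$. It is pure of weight $n-1$ by \cite{La}.

\begin{prop}\label{prop:ordinary}
(a) Suppose that $\Pi_x$ contains a non-zero $N_0$-fixed vector on which each $U_t$ acts by $\delta(t)$, for a character $\delta:T\to\overline\bZ_p^*$. Then $M_\Pi$ is ordinary over $F$, and its characters satisfy $\chi_j|_{K^*}=\delta_j$.

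(b) The restriction of $M_\pi$ to $K$ is of Tate type, and its periods are non-zero.
\end{prop}

\begin{proof}
(a) The given vector has non-zero image in the Jacquet module. Hence the Weil--Deligne representation $\rho$ of $\Pi_x\otimes|\det|^{(1-n)/2}$ has semisimplification $\bigoplus_j\delta_j|\cdot|^{1-j}$.

Let $\rho'$ be the Frobenius-semisimple Weil--Deligne representation of $M_\Pi$ over the Robba ring at $x$. We claim that $\rho'\cong\rho$. By (\cite{A2}, \S5) the twists of $\rho$ and $\rho'$ by any character have the same $L$-factor. So the same characters occur, with the same multiplicities, in the kernels of the two monodromy operators. Both representations are pure of weight $n-1$, by \cite{La} and (\cite{Cr}, \S10). Therefore each such character determines the length of its Jordan block. For $\rho$ these blocks account for the whole dimension $n$, and the claim follows.

In particular the special Newton polygon of $M_\Pi$ at $x$ has the slopes $0,1,\dots,n-1$. The eigenvalues of the $T_{y,i}$ are integral, so the generic Newton polygon lies on or above the polygon with these slopes. It also lies on or below the special polygon (\cite{K2}, Prop.~5.5.1). Hence the two polygons coincide.

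By (\cite{K2}, Thm.~5.5.2) the slope filtration over $K$ is then defined over the bounded Robba ring. By \cite{Ts} each $\chi_j|_{K^*}$ has finite order on the units, and $\chi_j|\cdot|^{1-j}$ is the Weil--Deligne representation of the $j$-th graded piece. Comparing slopes with $\rho$ gives $\chi_j|_{K^*}=\delta_j$.

(b) Here $\delta=1$. Suppose that the subquotient of slopes $i-1$ and $i$ splits over $K$. Then it splits over the bounded Robba ring, by the local full faithfulness theorem of \cite{K1}. This is impossible, since the monodromy operator of $\rho$ has a single Jordan block.
\end{proof}

We write $q_i=q_i(\pi)\in\widehat{K^*}\otimes_{\bZ_p}E$ for the periods of $M_\pi$ over $K$. We can now state the comparison theorem.

\begin{theo}\label{theo:main}
Let $\pi$ be a cuspidal automorphic representation of $\PGL_n(\bA)$ with $\pi_x\cong\St$, and let $1\le i\le n-1$. Then $v_K(q_i)\neq0$, and
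\[
\sL_i(\pi,\psi)=\psi(q_i)/v_K(q_i)\qquad\text{for all }\psi\in\Hom(K^*,E).
\]
\end{theo}

\begin{remark}\label{rem:history}
For $n=2$ the theorem is a form of the uniformization of the Jacobians of Drinfeld modular curves \cite{Dr,GkR}. We know of no earlier case with $n\ge3$.

Over number fields the right hand side is replaced by the Fontaine--Mazur $\sL$-invariant. The equality is then known for Hilbert modular forms of parallel weight two \cite{Sp2,GeR} and, under additional hypotheses, for definite unitary groups \cite{Di,Ge,GeR}. Conditional results for $\GL_n$ are given in \cite{BGW}. For varieties over $p$-adic fields uniformized by Drinfeld's space, related invariants were introduced in \cite{BdS}.
\end{remark}

\begin{coro}\label{cor:main}
Let $\pi$ and $\pi'$ be cuspidal representations of $G(\bA)$ which are Steinberg at $x$.

(a) The $F$-isocrystal $M_\pi$ over $K$ determines, and is determined by, the linear forms $\sL_i(\pi,\cdot)$.

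(b) We have $\sL_i(\pi,\cdot)=\sL_i(\pi',\cdot)$ for all $i$ if and only if $\pi'\cong\pi\otimes(\theta\circ\det)$ for a Hecke character $\theta$ with $\theta^n=1$ and $\theta_x=1$.

(c) The form $\sL_i(\pi,\cdot)$ is not an $E$-linear combination of the forms $\psi\mapsto\psi(a)$ with $a\in K^*$ algebraic over $F$.
\end{coro}

For $n=2$, part (c) is a form of Voloch's theorem on the transcendence of the Tate period \cite{Vo}, and we use his method.

\begin{proof}
Part (a) follows from the theorem and Lemma \ref{lem:determined}.

Since $K/F$ is separable, $\widehat{F_s^*}\otimes E$ injects into $\widehat{K_s^*}\otimes E$. By functoriality of \eqref{eq:kummer}, $q_i$ is the image of the period of $M_\pi$ over $F$. So $q_i$ is a non-zero vector of $\widehat{F_s^*}\otimes E$ on which $\Gal(F_s/F)$ acts through $\chi_{i+1}\chi_i^{-1}$.

(b) If the $\sL$-invariants agree, then $Eq_i(\pi)=Eq_i(\pi')$. Hence $\chi_{i+1}\chi_i^{-1}=\chi'_{i+1}\chi_i'^{-1}$ for all $i$, and $\theta=\chi_j'\chi_j^{-1}$ is independent of $j$. It is trivial on $K^*$, and $\theta^n=1$ because $\prod\chi_j=\prod\chi_j'=1$. The representations $\pi'$ and $\pi\otimes(\theta\circ\det)$ have the same Hecke polynomials at almost all places, so they are isomorphic. Conversely, a twist by such a $\theta$ does not change $M_\pi$ over $K$.

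(c) Otherwise $q_i$ is fixed by an open subgroup of $\Gal(F_s/F)$, so $\chi_{i+1}\chi_i^{-1}$ has finite order. Then for almost all $y$ the ratio of two roots of $P_y(\pi,Z)$ is $Q_y$ times a root of unity. This contradicts purity.
\end{proof}

\section{Hida families over function fields}
\label{sec:hida}

\paragraph{The setting} We need to vary several places at once. Let $\Sigma_0$ be a finite set of places at which $\pi$ is Steinberg, and let $\Sigma\subseteq\Sigma_0$ be non-empty. Let $\cK_v$ be the upper triangular Iwahori subgroup for $v\in\Sigma_0$, and the group of Section \ref{sec:linv} otherwise. Let $f$ span the line of vectors in $\pi$ fixed by $\prod_v\cK_v$. Put
\[
\cK^\Sigma=\prod_{v\notin\Sigma}\cK_v,\qquad Y=G(F)\backslash G(\bA)/\cK^\Sigma .
\]
In this section $T$, $T_0$, $T^+$ and $N_0$ denote products over the places in $\Sigma$. Let $I_m\subset\prod_{v\in\Sigma}G(\cO_v)$ be the group of elements which are upper triangular modulo $\varpi_v^m$ for all $v\in\Sigma$.

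By Proposition \ref{prop:ordinary} there is a finite set $S\supseteq\Sigma_0$ such that, for $y\notin S$, the representation $\pi_y$ is unramified and all eigenvalues of the $T_{y,i}$ on $f$ are units. Let $\bT$ be the commutative $\cO$-algebra generated by the $T_{y,i}$ with $y\notin S$ and the $U_t$ with $t\in T^+$. It acts on $f$ through a homomorphism $\lambda_\pi:\bT\to\cO$ with $\lambda_\pi(U_t)=1$.

Fix a homomorphism $w:T_0\to\bZ_p$. Put $\Lambda=\cO[\![s]\!]$ and $\kappa(t)=(1+s)^{w(t)}$ for $t\in T_0$. A character of $T_0$ of finite order will be viewed as a character of $I_m$ for large $m$.

\begin{df}
(a) A homomorphism $\bT\to\overline\bZ_p$ is \emph{classical} if it takes the $U_t$ to units and is the system of eigenvalues of a $\cK^\Sigma N_0$-fixed vector in a cuspidal representation.

(b) A \emph{family of weight $w$} consists of a domain $\bJ\supseteq\Lambda$, finite over $\Lambda$, and $\cO$-algebra homomorphisms $\lambda:\bT\to\bJ$ and $z_0:\bJ\to\cO$. We require that $\lambda(U_t)=\kappa(t)$ for $t\in T_0$, that $z_0(s)=0$ and $z_0\circ\lambda=\lambda_\pi$, and that $z\circ\lambda$ is classical for infinitely many arithmetic points $z$. Here an \emph{arithmetic point} is an $\cO$-algebra homomorphism $z:\bJ\to\overline\bZ_p$ such that $z(1+s)$ is a root of unity.

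(c) A \emph{first order eigenform of weight $w$} is a bounded $N_0$-invariant function $\tilde f:Y\to E[\vep]$ with the following properties. It is a uniform limit of functions invariant under open subgroups, it reduces to $f$ modulo $\vep$, it is an eigenfunction of $\bT$, and $U_t\tilde f=(1+\vep w(t))\tilde f$ for $t\in T_0$.
\end{df}

\begin{prop}\label{prop:hida}
There is a family $\lambda:\bT\to\bI$ of weight $w$ with the following properties.

(a) The completed local ring of $\bI$ at $\ker z_0$ is $E[\![s]\!]$.

(b) For all but finitely many arithmetic points $z$, the system $z\circ\lambda$ is classical, and its cuspidal representation $\Pi_z$ is Steinberg at all places of $\Sigma_0\setminus\Sigma$.

(c) Every family of weight $w$ is obtained from $\lambda$ by a homomorphism of $\Lambda$-algebras $\bI\to\bJ$ compatible with $z_0$.

(d) There is a first order eigenform of weight $w$ on which the operators $U_t$ at the places of $\Sigma_0\setminus\Sigma$ act as the identity. Every first order eigenform of weight $w$ has the system of eigenvalues $\lambda\bmod s^2$, where $s=\vep$.
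\end{prop}

We prepare the proof with two lemmas. The first is a standard kind of consequence of reduction theory. We include the argument because we need it over $\bZ$.

\begin{lemma}\label{lem:fg}
Let $y\notin S$. There is a compact open subset $Y^0\subset Y$ which generates the free abelian group $\bZ[Y]$ as a module over $\bZ[T_{y,1},\dots,T_{y,n-1}]$.
\end{lemma}

\begin{proof}
A point $g\in Y$ defines a vector bundle $\cV$ of rank $n$ on $X$, up to twist. Let $\beta=(\beta_1\ge\dots\ge\beta_n)$ be its Harder--Narasimhan slopes, let $\bar\beta$ be their mean, and put $\|g\|^2=\sum(\beta_j-\bar\beta)^2$. This function takes values in a discrete set. Let $d=\deg y$, and let $Y^0$ be the compact open set on which $\beta_i-\beta_{i+1}\le d$ for all $i$.

Suppose that $\beta_i-\beta_{i+1}>d$, and let $\cW\subset\cV$ be the Harder--Narasimhan subbundle of rank $i$. Choose $\cV(-y)\subset\cV'\subset\cV$ such that $\cV'/\cV(-y)$ is a complement of the fibre of $\cW$ at $y$. The slopes of $\cV'$ are $\beta'=\beta-\nu_0$, where $\nu_0=(d,\dots,d,0,\dots,0)$ has $i$ non-zero entries. In particular $\beta'_i>\beta'_{i+1}$, and the corresponding point $g'\in Y$ satisfies $\|g'\|<\|g\|$.

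The element $T_{y,n-i}[g']$ is the sum of the points given by the bundles $\cV'\subset\cV''\subset\cV'(y)$ with $\cV''/\cV'$ of length $i$. One of these is $\cV$. Slopes are monotone under inclusions of bundles of equal rank. So $\cV''$ has slopes $\beta'+\nu$ with $\nu\in[0,d]^n$ and $\sum\nu_j=id$. We have $|\nu|\le|\nu_0|$ and $\langle\beta',\nu\rangle\le\langle\beta',\nu_0\rangle$, and the second inequality is strict unless $\nu=\nu_0$.

If $\nu=\nu_0$, let $\cW''$ be the Harder--Narasimhan subbundle of rank $i$ of $\cV''$. Then $\cW''(-y)\subset\cV'$ has the same degree as $\cW(-y)$, so it equals $\cW(-y)$. Hence $\cV''=\cV'+\cW=\cV$.

Thus $[g]-T_{y,n-i}[g']$ is an integral combination of points of norm smaller than $\|g\|$. We conclude by induction on $\|g\|$.
\end{proof}

\begin{lemma}\label{lem:aut}
Let $\cA$ be the space of all functions $Y\to\overline\bQ_p$ on which $I_m$ acts through a given character of $T_0$ of finite order. For $\xi:\bT\to\overline\bQ_p$ let $\cA_\xi$ be the generalized eigenspace.

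(a) If $m=1$ and the character is trivial, then $\cA_{\lambda_\pi}$ is spanned by $f$.

(b) If $\cA_\xi$ is non-zero and finite-dimensional, then $\xi$ occurs in a cuspidal representation.
\end{lemma}

\begin{proof}
Generalized eigenfunctions are automorphic forms. The space of automorphic forms is the direct sum of the cusp forms and a subspace whose irreducible subquotients are constituents of representations induced from cuspidal representations of proper Levi subgroups. Conversely, all such constituents are automorphic (see \cite{BJ,MW}). Part (a) now follows from the classification theorem of Jacquet and Shalika \cite{JS} and multiplicity one.

For (b), suppose that $\xi$ occurs in $\Ind(\tau)$ with $\tau$ cuspidal on a proper Levi subgroup. Let $\chi$ vary in the torus of unramified characters of this Levi subgroup. The vectors of the given level and character in $\Ind(\tau\otimes\chi)$ form a vector bundle on the torus with an action of $\bT$. Every component of its spectral cover dominates the torus, and the Satake parameter at a place outside $S$ determines $\chi$ up to finitely many choices. So $\xi$ is not isolated among the systems of eigenvalues in $\cA$.

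By Lemma \ref{lem:fg}, $\cA$ is the dual of a finitely generated module over a finitely generated quotient of $\bT\otimes\overline\bQ_p$. Its generalized eigenspace at a non-isolated point of the support has infinite dimension.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hida}]
\emph{Step 1: the module of ordinary forms.} Fix $y_0\notin S$. Put $a_i=\lambda_\pi(T_{y_0,i})$ and $R=\Lambda[\![s_1,\dots,s_{n-1}]\!]$. Let $\fa\subset R$ be an open ideal, and let $m$ be so large that $\kappa\bmod\fa$ is a character of $I_m$. Let $N(\fa,m)$ be the quotient of $(R/\fa)[Y]$ by the relations
\[
[gk]=\kappa(k)[g]\quad(k\in I_m),\qquad T_{y_0,i}[g]=(a_i+s_i)[g].
\]
It is a $\bT$-module, and it is finite by Lemma \ref{lem:fg}. Linear maps from it to an $R/\fa$-module are the functions on $Y$ which satisfy the same relations.

If $t$ is strictly dominant at all places of $\Sigma$, then $I_mtI_{m+1}=\coprod_\nu\nu tI_{m+1}$ with $\nu\in N_0/tN_0t^{-1}$. Hence, as usual in Hida theory \cite{Hi}, $U_t$ kills the kernel of the surjection $N(\fa,m+1)\to N(\fa,m)$. So the largest direct summand $N(\fa)$ on which $U_t$ is invertible does not depend on $m$. Its formation commutes with passing to quotients of $R/\fa$. Therefore $\cM=\varprojlim N(\fa)$ is a finitely generated $R$-module with $\cM/\fa\cM=N(\fa)$.

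\emph{Step 2: $\cM$ is flat over $\Lambda$.} Let $\fb\subset\Lambda$ be an open ideal. We claim that, for large $m$, the character $\kappa\bmod\fb$ is trivial on the stabilizer in $I_m$ of every point of $Y$.

Such a stabilizer is conjugate to a finite subgroup of $G(F)$. Since $\kappa\bmod\fb$ has $p$-power order, it suffices to consider elements $k$ of $p$-power order. These are unipotent over an algebraic closure, so $k^{p^b}=1$ for a fixed $b$ with $p^b\ge n$. The diagonal part of $k$ modulo $\varpi_v^m$ then has order dividing $p^b$. It is therefore congruent to $1$ modulo $\varpi_v^{\lceil m/p^b\rceil}$, which proves the claim.

Consequently the quotient $L$ of $(\Lambda/\fb)[Y]$ by the relations $[gk]=\kappa(k)[g]$ is free over $\Lambda/\fb$. It is finitely generated over $(\Lambda/\fb)[s_1,\dots,s_{n-1}]$, where $s_i$ acts as $T_{y_0,i}-a_i$. The module $\cM/\fb\cM$ is a direct summand of the $(s_1,\dots,s_{n-1})$-adic completion of $L$, so it is flat over $\Lambda/\fb$. By the local criterion, $\cM$ is flat over $\Lambda$. In particular $p,s$ is a regular sequence on $\cM$.

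\emph{Step 3: the ring $\bI$.} Let $\fT$ be the image of $R\otimes_\cO\bT$ in $\End_R(\cM)$, a finite $R$-algebra. The form $f$ defines a homomorphism $z_0:\fT\to\cO$ which extends $\lambda_\pi$ and kills $s$ and the $s_i$. Let $\fp$ be its kernel.

Linear forms on $(\cM/s\cM)_\fp$ killed by a power of $\fp$ are generalized eigenfunctions on $Y/I_1$. By Lemma \ref{lem:aut}(a) we get $(\cM/s\cM)_\fp=E$. Hence the faithful module $\cM_\fp$ is cyclic, so $\cM_\fp\cong\fT_\fp$. As $s$ is a non-zero-divisor, $\fT_\fp$ is a discrete valuation ring with completion $E[\![s]\!]$.

Let $\fq$ be the minimal prime of $\fT$ contained in $\fp$, and put $\bI=\fT/\fq$. This is a complete local domain, hence catenary, and so it has dimension two. We claim that $\bI/(p,s)$ is Artinian. If not, there is a prime $\fr\supseteq\fq+(p,s)$ such that $\fr/\fq$ has height one. Since $\fq$ is an associated prime of $\cM$, the module $\cM_\fr$ has depth at most one. This contradicts Step 2. So $\bI$ is finite over $\Lambda$ and contains $\Lambda$, and (a) holds.

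\emph{Step 4: proof of (b).} Let $z$ be an arithmetic point of $\bI$, and let $\Phi\in\Lambda$ be the minimal polynomial of $z(s)$. For all but finitely many $z$, the only minimal prime of $\fT$ contained in $\ker z$ is $\fq$. Then the localization of $\cM/\Phi\cM$ at $\ker z$ is non-zero and of finite length. By Step 1 this means that $\cA_{z\circ\lambda}$, formed with the character $z\circ\kappa$, is non-zero and finite-dimensional. So $z\circ\lambda$ is classical by Lemma \ref{lem:aut}(b). In particular $\lambda$ is a family.

For $v\in\Sigma_0\setminus\Sigma$ the Iwahori--Hecke algebra at $v$ acts on $\cM_\fp\cong\fT_\fp$ through a character. Its standard generators satisfy separable equations over $\bQ$, namely $(Z+1)(Z-Q_v)=0$ or $Z^n=1$. So this character is constant, and it is the one by which the algebra acts on $f$. The same then holds on the localization of $\cM$ at all but finitely many $z$. For these $z$ we have $\Pi_{z,v}\cong\St$.

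\emph{Step 5: proof of (c).} Let $\lambda':\bT\to\bJ$ be a family. Since $\bJ$ is a complete local ring, $s_i\mapsto\lambda'(T_{y_0,i})-a_i$ makes it an $R$-algebra. A cusp form with eigenvalues $z\circ\lambda'$ is bounded, so it defines a non-zero linear form on $\cM$. Thus the composite of $R\otimes\bT\to\bJ$ with $z$ factors through $\fT$ for infinitely many $z$. The kernels of these $z$ have intersection zero, so we obtain a map $\fT\to\bJ$. Its kernel is a prime contained in $\fp$ which does not contain $s$. Hence it is $\fq$.

\emph{Step 6: proof of (d).} The image of $\cM$ in $\cM_\fp/s^2\cM_\fp\cong E[\vep]$ is finitely generated over $\cO$, because it is killed by $(s,s_1,\dots,s_{n-1})^2$. So, after scaling, the map $Y\to\cM\to E[\vep]$ is a first order eigenform. The assertion on $\Sigma_0\setminus\Sigma$ follows from Step 4.

Conversely, the eigenvalues of a first order eigenform, together with $s\mapsto\vep$, make $E[\vep]$ an $R\otimes\bT$-algebra. The values of the form generate a stable $\cO$-lattice. Reducing this lattice modulo the powers of $p$ shows that the form defines an equivariant map $\cM\to E[\vep]$, which is non-zero modulo $\vep$. So the eigenvalues factor through a map $\fT_\fp\to E[\vep]$ with $s\mapsto\vep$. By Step 3 there is only one such map of $E$-algebras.
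\end{proof}

\paragraph{Tangent vectors} The map $t\mapsto\lambda(U_t)$ extends to a character $\delta:T\to\bI^*$. Using $\bI\subset E[\![s]\!]$ we define $\eta_w\in\Hom(T,E)$ by
\begin{equation}\label{eq:eta}
\delta(t)\equiv1+\eta_w(t)s\pmod{s^2}.
\end{equation}
Its restriction to $T_0$ is $w$.

For $y\notin S$ the elements $\lambda(T_{y,i})$ are units. By Hensel's lemma there are unique $u_{y,j}\in\bI^*$ such that
\begin{equation}\label{eq:roots}
\lambda(P_y)(Z)=\prod_{j=1}^n\big(Z-Q_y^{j-1}u_{y,j}\big).
\end{equation}

\begin{lemma}\label{lem:chars}
Let $\Sigma=\{x\}$. There are characters $\boldsymbol\chi_j:\Gal(F_s/F)\to\bI^*$, unramified outside $S$, with $\boldsymbol\chi_j(\mathrm{Frob}_y)=u_{y,j}$ and $\boldsymbol\chi_j|_{K^*}=\delta_j$.
\end{lemma}

\begin{proof}
Let $z$ run through the points of Proposition \ref{prop:hida}(b). By Proposition \ref{prop:ordinary}(a), the $j$-th character of $M_{\Pi_z}$ restricts to $z\circ\delta_j$ on $K^*$. By \eqref{eq:roots} it is unramified outside $S$ and takes the value $z(u_{y,j})$ at $\mathrm{Frob}_y$. The compact ring $\bI$ embeds as a closed subring of $\prod_z\overline\bZ_p$. By Chebotarev's theorem the product of these characters takes values in it.
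\end{proof}

\begin{prop}\label{prop:autvanish}
Let $\Sigma=\Sigma_0=\{x\}$. Then $c_i(\eta_w^{(i)})=0$ for all $w$ and $i$.
\end{prop}

\begin{proof}
Let $\tilde f$ be a first order eigenform of weight $w$. After scaling, its values and eigenvalues lie in an $\cO$-order $A\subset E[\vep]$. Consider the smooth functions $Y\to A/p^r$ on which the $T_{y_0,j}$ act by their eigenvalues on $\tilde f$. By Lemma \ref{lem:fg} they form an admissible representation of $G(K)$.

Apply \eqref{eq:adj} to $\tilde f\bmod p^r$, pass to the limit over $r$, and invert $p$. We obtain an $E[\vep]$-linear equivariant map $\widetilde\Psi$ from $I(\eta_w)$ to the functions $Y\to E[\vep]$, with $\widetilde\Psi(\vep u)=\vep\Psi(u)$. The coefficient of $\vep$ in $\widetilde\Psi(\cdot)(1,h)$ is a $\Gamma_h$-invariant linear form on $I(\eta_w)\supset\sE_i(\eta_w)$ which extends $\mu_h$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:line}(b)]
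Let $\psi=\eta^{(i)}$, and write $\eta|_{T_0}=\sum_ke_kw_k$ with $e_k\in E$ and $w_k:T_0\to\bZ_p$. Then $\eta-\sum e_k\eta_{w_k}$ is trivial on $T_0$. Hence
\begin{equation}\label{eq:decomp}
\psi=\sum_ke_k\,\eta_{w_k}^{(i)}+e\,v_K
\end{equation}
for some $e\in E$. By Proposition \ref{prop:autvanish} we have $c_i(\psi)=e\,c_i(v_K)$.
\end{proof}

\section{Deforming the $F$-isocrystal in the presence of five Steinberg places}
\label{sec:five}

In this section $\Sigma=\{x\}$. We assume that $\Sigma_0$ contains four further places $\infty,v_1,v_2,v_3$, and that $\infty$ has degree one over the field of constants.

\begin{prop}\label{prop:five}
Under these assumptions $\eta_w^{(i)}(q_i)=0$ for all $w$ and $i$.
\end{prop}

\paragraph{Moduli of $\mathcal D$-elliptic sheaves} Let $B$ be the central division algebra over $F$ with invariants $1/n$ at $v_1$, $-1/n$ at $v_2$ and $0$ elsewhere. We use the following level in $B^*(\bA^\infty)$: the maximal compact subgroups at $v_1$ and $v_2$, the first principal congruence subgroup at $v_3$, the preimage of $I_m$ in $\GL_n(\cO_x)$ at $x$, and the preimage of $\cK_v$ in $\GL_n(\cO_v)$ at all other places. Let $\cX_m\to X\setminus S$ be the moduli scheme of $\mathcal D$-elliptic sheaves of this level, modulo index shift. We need the following results.

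\smallskip
(i) The morphism $\cX_m\to X\setminus S$ is smooth and projective of relative dimension $n-1$. Shrinking the level at $x$ gives finite \'etale coverings. The Hecke operators at a place $v\ne\infty$ act by finite \'etale correspondences away from the fibre over $v$ (\cite{LRS}, \S\S4--7).

(ii) The semisimplified $\ell$-adic cohomology of the geometric generic fibre of the tower is $\bigoplus V_\Pi\otimes\Pi^\infty$. The sum runs over the automorphic representations $\Pi$ of $B^*(\bA)$ with $\Pi_\infty$ trivial or Steinberg. Let $\Pi_\infty\cong\St$, and let $m(\Pi)$ be the multiplicity of $\Pi$. Then $V_\Pi$ lies in degree $n-1$, and for almost all $y$ the characteristic polynomial of $\mathrm{Frob}_y$ on it is $P_y(\Pi,Z)^{m(\Pi)}$ (\cite{LRS}, Thms.~14.9 and 14.12). We normalize the Hecke action so that $\Pi$, and not its contragredient, occurs in this formula.

(iii) A cuspidal representation of $\GL_n(\bA)$ which is Steinberg at $v_1$ and $v_2$ transfers to $B^*(\bA)$, with trivial components at $v_1$ and $v_2$. Multiplicity one and strong multiplicity one hold for $B^*$ \cite{BR}.
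\smallskip

We apply this to $\pi$ and to the representations $\Pi_z$ of Proposition \ref{prop:hida}(b). For them the formula in (ii) holds at every $y\notin S$, by \cite{La} and Chebotarev's theorem. By \cite{KM} the same description applies to the crystalline cohomology of the fibre over $y$, with its action of Frobenius and of the Hecke operators away from $y$.

The centre of $B^*(\bA^\infty)$ and the Iwahori subgroup at $v_3$ act on all $\cX_m$ through a finite group $\Delta$. Choose an element $\mathsf t\in\bT$, a polynomial in the $T_{y,i}$, which vanishes on $\pi$ and on no other automorphic representation contributing to the cohomology of $\cX_1$. Let $S_1$ be the union of $S$ and the places involved in $\mathsf t$. If $H$ is an $E$-vector space on which $\Delta$ and $\mathsf t$ act, let $H_\pi$ be the generalized kernel of $\mathsf t$ on $H^\Delta$.

The relative crystalline cohomology of $\cX_1$ over $X\setminus S_1$ is overconvergent \cite{MT}. So is its $\pi$-part with coefficients in $E$, by full faithfulness \cite{K1}. By (ii) and (iii) this part lies in degree $n-1$, has rank $n$, and has the Frobenius polynomials $P_y(\pi,Z)$. It is therefore isomorphic to $M_\pi$, by the Chebotarev theorem for isocrystals (\cite{A2}, \S3). The only eigenvalue of $U_t$ on it is $1$.

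\paragraph{Cohomology with coefficients in $\Lambda$-modules} Let $y\notin S_1$, and let $A$ be one of the rings in the diagram
\begin{equation}\label{eq:bases}
F\longrightarrow F_y\longleftarrow\cO_y\longrightarrow k_y .
\end{equation}
Using a uniformizer at $y$ which lies in $F$ as a $p$-basis, we lift this diagram to the rings $\cC(A)$, compatibly with Frobenius.

A finite $\Lambda$-module $N$ defines through $\kappa$ a locally constant \'etale sheaf $\mathcal N$ on $\cX_m$ for large $m$. Let $u$ be the projection from the crystalline to the \'etale topos, and consider
\begin{equation}\label{eq:crys}
H^k\big((\cX_{m,A})_{\text{\'et}},\,Ru_*\cO_{\cX_{m,A}/\cC(A)}\otimes^L_{\bZ_p}\mathcal N\big).
\end{equation}
These groups form a $\delta$-functor in $N$. If $N$ is the residue field of $\Lambda$, they are sums of de Rham cohomology groups. So they are always finitely generated over $\cC(A)$. If $N$ is free over $\bZ/p^r$, they are the crystalline cohomology groups over $\cC(A)/p^r$ of the unit-root crystal attached to $\mathcal N$. They then carry a Frobenius and a Gauss--Manin connection \cite{BO}, which commute with the Hecke operators.

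Fix a strictly dominant $t$. Since $\cC(A)$ is a complete local ring, \eqref{eq:crys} is the direct sum of a part on which $U_t$ is topologically nilpotent and a part $H^k(A,N)$ on which $U_t$ is bijective. The latter does not depend on $m$, by the double coset identity in Step 1 above.

For a finitely generated $\Lambda$-module $N$ we define $H^k(A,N)$ as the inverse limit over the finite quotients of $N$. Inverse limits of finitely generated $\cC(A)$-modules are exact. With the Artin--Rees lemma it follows that $H^\bullet(A,\cdot)$ is a $\delta$-functor. For $N=\cO=\Lambda/s$ we recover the ordinary part of the crystalline cohomology of $\cX_{1,A}$. Thus $H^k(A,\cO)[1/p]_\pi$ vanishes for $k\ne n-1$, and for $k=n-1$ it is the restriction $M_A$ of $M_\pi$ to $A$. Put
\[
\widetilde M_A=H^{n-1}(A,\Lambda/s^2)[1/p]_\pi .
\]
The operator $\mathsf t$ satisfies a polynomial equation over $E$ on $H^\bullet(A,\cO)[1/p]$, hence also on $H^\bullet(A,\Lambda/s^2)[1/p]$. So the $\pi$-parts are direct summands, and the long exact sequence gives
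\begin{equation}\label{eq:deform}
0\longrightarrow M_A\stackrel{s}{\longrightarrow}\widetilde M_A\longrightarrow M_A\longrightarrow0.
\end{equation}
Hence $\widetilde M_A$ is an $F$-isocrystal, flat over $E[s]/s^2=E[\vep]$. By the five lemma it is compatible with the three base changes in \eqref{eq:bases}.

Let $\tilde\chi_j:\Gal(F_s/F)\to E[\vep]^*$ be the characters of the graded pieces of $\widetilde M_F$.

\begin{lemma}\label{lem:identify}
We have $\tilde\chi_j=\boldsymbol\chi_j\bmod s^2$.
\end{lemma}

\begin{proof}
Let $y\notin S_1$, write $Q_y=p^d$, and put $\phi=\varphi^d$. The isocrystal $\widetilde M_{\cO_y}$ has constant Newton polygon. So $\tilde\chi_j$ is unramified at $y$, and $\phi$ acts on the part of slope $j-1$ of $\widetilde M_{k_y}$ by $Q_y^{j-1}\tilde\chi_j(\mathrm{Frob}_y)$. By Chebotarev's theorem it suffices to show that this scalar is $Q_y^{j-1}u_{y,j}\bmod s^2$.

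The profinite $\Lambda$-module $H^k(k_y,\Lambda)$ is finitely generated, since its quotient by $s$ embeds in $H^k(k_y,\cO)$. Put $\cH=\bigoplus_kH^k(k_y,\Lambda)[1/p]^\Delta$, and let $\widehat\cH$ be its completion at the ideal $(s,\mathsf t)$. The long exact sequence for multiplication by $s$ and Nakayama's lemma show that $\widehat\cH$ lies in degree $n-1$ and is free over $E[\![s]\!]$. They also give $\widehat\cH/s=M_{k_y}$ and $\widehat\cH/s^2=\widetilde M_{k_y}$.

The $n$ eigenvalues of $\phi$ on $M_{k_y}$ are distinct. Therefore $\widehat\cH=\bigoplus_j\widehat\cH_j$, where $\widehat\cH_j$ lifts the part of slope $j-1$ and is free of rank one over $W(k_y)\otimes_{\bZ_p}E[\![s]\!]$. Since $\phi$ commutes with $\varphi$, it acts on $\widehat\cH_j$ by a scalar $b_j\in E[\![s]\!]$. We claim that $b_j=Q_y^{j-1}u_{y,j}$.

Let $C$ be the $\Lambda[1/p]$-algebra generated by $\mathsf t$ and $\phi$ in $\End(\cH)$. Suppose that a polynomial $\Theta$ over $\Lambda[1/p]$ satisfies $\Theta(\mathsf t,\phi)=0$ in $C$. Let $z$ be as in Proposition \ref{prop:hida}(b), and let $\Phi$ be the minimal polynomial of $z(s)$. By the long exact sequence, $\Theta(\mathsf t,\phi)^2$ kills $H^{n-1}(k_y,\Lambda/\Phi)[1/p]^\Delta$. This is the ordinary $\Delta$-invariant crystalline cohomology at a finite level, with character $z\circ\kappa$. Since $\Pi_z$ is Steinberg at $\infty$, $v_1$ and $v_2$, it contributes to this space by (ii) and (iii). Hence
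\[
z\big(\Theta(\lambda(\mathsf t),Q_y^{j-1}u_{y,j})\big)=0 .
\]
As this holds for infinitely many $z$, the element in parentheses vanishes in $\bI$.

So there is a homomorphism $C\to\bI[1/p]\subset E[\![s]\!]$ with $\mathsf t\mapsto\lambda(\mathsf t)$ and $\phi\mapsto Q_y^{j-1}u_{y,j}$. It extends to the completion of $C$ at the preimage of $(s)$. This completion acts faithfully on $\widehat\cH_j$, so the relation $\phi=b_j$ holds in it. The claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:five}]
Restrict $\widetilde M_F$ to $K$. By \eqref{eq:deform} we obtain a deformation of the restriction of $M_\pi$ to $K$. By Lemmas \ref{lem:identify} and \ref{lem:chars} and by \eqref{eq:eta}, the characters of its graded pieces are $1+\vep(\eta_w)_j$. Now apply Lemma \ref{lem:GS}.
\end{proof}

\section{Base change and the proof of the comparison theorem}
\label{sec:bc}

We return to an arbitrary $\pi$ with $\pi_x\cong\St$, and we take $\Sigma=\Sigma_0=\{x\}$. Fix $w:T_0\to\bZ_p$, and let $\lambda:\bT\to\bI$ be the family of Proposition \ref{prop:hida}.

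Choose a finite abelian extension $F'/F$ of degree $r\ge5$ which contains $k_x$, is unramified at $S$, and in which $x$ splits completely. For instance, take the compositum of the constant field extension $k_xF$ with sufficiently many Artin--Schreier extensions $Z^p-Z=a$, where the functions $a$ vanish on $S$. The places $x_1,\dots,x_r$ above $x$ have degree one and completion $K$.

By \cite{La} a cuspidal representation $\Pi$ has a base change $\Pi'$ to $F'$, compatible with local base change at every place. It is cuspidal unless $\Pi$ is isomorphic to its twist by a non-trivial character of $\Gal(F'/F)$. This does not happen for $\pi$ or for the $\Pi_z$, because their $T_{y,1}$-eigenvalues are non-zero for all $y\notin S$. The isocrystal $M_{\pi'}$ is the pull-back of $M_\pi$, so the periods of $\pi'$ at $x_1$ are $q_1,\dots,q_{n-1}$.

We apply Section \ref{sec:hida} to $\pi'$, with $\Sigma_0'=\{x_1,\dots,x_r\}$ and with $S'$ the set of places above $S$. Let $\eta'_w\in\Hom(T,E)$ be the tangent vector \eqref{eq:eta} for $\Sigma'=\{x_1\}$ and the weight $w$.

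\begin{prop}\label{prop:bc}
We have $\eta'_w=\eta_w$.
\end{prop}

\begin{proof}
Let $\bT'$ be the Hecke algebra for $\Sigma'=\Sigma_0'$, and put $w'(t_1,\dots,t_r)=\sum_kw(t_k)$. Let $\eta\in\Hom(T,E)$ be the component at $x_1$ of the tangent vector for the weight $w'$. We show that $\eta_w=\eta=\eta_w'$.

Define $\lambda':\bT'\to\bI$ as follows. At each $x_k$ put $\lambda'(U_t)=\lambda(U_t)$. For a place $y'$ of residue degree $e$ above $y\notin S$ put
\[
\lambda'(P_{y'})(Z)=\prod_j\big(Z-(Q_y^{j-1}u_{y,j})^e\big).
\]
The coefficient of $Z^{n-i}$ is divisible by $Q_{y'}^{i(i-1)/2}$, so this defines elements $\lambda'(T_{y',i})\in\bI$.

Let $z$ be as in Proposition \ref{prop:hida}(b). Unramified base change preserves conductor exponents, so $\Pi_z'$ has a fixed vector of the required level outside $\Sigma_0'$. Its component at each $x_k$ is $\Pi_{z,x}$. Hence $z\circ\lambda'$ is classical, and $\lambda'$ is a family of weight $w'$ through $\pi'$. Parts (a) and (c) of Proposition \ref{prop:hida} give $\eta=\eta_w$.

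For each $k$ let $f'+\vep f_k$ be the first order eigenform of Proposition \ref{prop:hida}(d) for $\Sigma'=\{x_k\}$ and the weight $w$. Here $f'$ is the chosen vector of $\pi'$. The operators $U_t$ at the places $x_l$ with $l\neq k$ act on this form as the identity. So it is an eigenfunction of $\bT'$, with eigenvalues $\lambda_{\pi'}+\vep\partial_k$, say. Then $f'+\vep\sum_kf_k$ is a first order eigenform of weight $w'$ with eigenvalues $\lambda_{\pi'}+\vep\sum_k\partial_k$. The operator $U_t$ at $x_1$ acts on it by $1+\vep\eta_w'(t)$. The uniqueness in Proposition \ref{prop:hida}(d) gives $\eta=\eta'_w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Proposition \ref{prop:five} applies to $\pi'$ at $x_1$. Together with Proposition \ref{prop:bc} it gives $\eta_w^{(i)}(q_i)=0$ for every $w$.

Let $\psi\in\Hom(K^*,E)$, and write it as in \eqref{eq:decomp}. We have seen that $e=\sL_i(\pi,\psi)$. Evaluating \eqref{eq:decomp} at $q_i$ yields
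\[
\psi(q_i)=\sL_i(\pi,\psi)\,v_K(q_i).
\]
By Proposition \ref{prop:ordinary}(b) the left hand side is non-zero for some $\psi$. Hence $v_K(q_i)\neq0$, and \eqref{eq:main} follows.
\end{proof}

\end{document}
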